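\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{\bf Remark}
\numberwithin{equation}{section}
\newcommand{\id}{\mathrm{id}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fw}{\mathfrak w}

\begin{document}

\title{Open sets of diffeomorphisms with long-range dependence and a degenerate non-Gaussian empirical process.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On every closed manifold of large dimension, we construct a $C^r$-open set of diffeomorphisms each of which has a mixing physical measure with non-summable correlations. The central limit theorem fails for all smooth observables outside a hyperplane. The empirical process behaves like that of an intermittent map: it is tight in ${\mathbb L}^2$ under the same normalization, and its limit points are degenerate and non-Gaussian. In place of the neutral fixed point we use an invariant set whose neutrality is restored by the dynamics itself after any small perturbation.
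\end{abstract}

\section{Introduction and main results.}

Let $T_\gamma$ be the map of Liverani, Saussol and Vaienti (1999), equal to $x(1+2^\gamma x^\gamma)$ on $[0,1/2[$ and to $2x-1$ on $[1/2,1]$. It models the intermittency described by Pomeau and Manneville (1980): chaotic bursts alternate with long laminar phases near the neutral fixed point $0$. Let $\gamma\in]1/2,1[$, and let $\nu$ be the absolutely continuous invariant probability. The following facts are known.
\begin{enumerate}
\item {\em Correlations.} For H\"older observables they decay like $n^{1-1/\gamma}$ (Young (1999), Sarig (2002)). They are not summable, so the iterates are {\em long-range dependent}.
\item {\em Birkhoff sums.} They fluctuate on the scale $n^\gamma$, with a stable limit (Gou\"ezel (2004)).
\item {\em Empirical process.} Dedecker, Dehling and Taqqu (2015) proved that, once multiplied by $n^{1-\gamma}$, it converges in ${\mathbb L}^2$ to a degenerate process. The limit is a single stable variable times the distribution function of $\delta_0-\nu$.
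\end{enumerate}

All of this disappears if the derivative at $0$ is changed. The known diffeomorphisms with polynomial decay of correlations are equally fragile, because they are also built around a neutral orbit; see Alves and Pinheiro (2008) or Pesin, Senti and Shahidi (2020). Slow mixing can persist within special classes, such as stadium billiards (B\'alint and Gou\"ezel (2006)) or random maps with common fixed points (Kalle and Zeegers (2022)). But in the classical open sets of smooth chaotic systems, correlations decay faster than any power and the central limit theorem holds. Examples are Axiom A attractors, mostly contracting systems (Dolgopyat (2000)) and Viana maps (Gou\"ezel (2006)).

It is therefore natural to ask whether long-range dependence in smooth dynamics is always the result of fine tuning. We show that it is not. To our knowledge, no open set of diffeomorphisms with a polynomially mixing SRB measure was known, even with summable correlations.

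Write $S_n\varphi=\sum_{k=1}^n\varphi\circ T^k$. An invariant probability $\nu$ is {\em physical} if the empirical measures of a set of points of positive volume converge to $\nu$. We write $a_n\asymp b_n$ if $a_n/b_n$ is bounded away from $0$ and $\infty$ for large $n$.

\begin{thm}\label{main}
There are integers $d_0$ and $r_0$ with the following property. Let $\mathcal M$ be a closed manifold of dimension at least $d_0$, and let $r_0\le r\le\infty$. For every $\gamma$ in a dense subset of $]1/2,1[$, there is a non-empty open set $\mathcal U\subset\mathrm{Diff}^r(\mathcal M)$ such that every $T\in\mathcal U$ has a mixing physical SRB measure $\nu$, and a second invariant probability $m\ne\nu$, for which the following results hold.
\begin{enumerate}
\item For all H\"older functions $\varphi,\psi$,
$$\mathrm{Cov}_\nu(\varphi,\psi\circ T^n)=O(n^{1-1/\gamma}).$$
\item If $\varphi$ is H\"older and $m(\varphi)\neq\nu(\varphi)$, then
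$$\mathrm{Var}_\nu(S_n\varphi)\asymp n^{3-1/\gamma}.$$
Hence the exponent in Item 1 is optimal, and the correlations of $\varphi$ are not summable.
\end{enumerate}
\end{thm}

The measure $m$ plays the part of $\delta_0$. The next result says that the fluctuations of the empirical measure all point in the direction $m-\nu$.

\begin{thm}\label{limit}
Let $T\in\mathcal U$. There are real random variables $Z_n$ on $(\mathcal M,\nu)$ such that the following results hold.
\begin{enumerate}
\item For every H\"older function $\varphi$ with values in a separable Hilbert space,
$$n^{-\gamma}\big(S_n\varphi-n\nu(\varphi)\big)-Z_n\big(m(\varphi)-\nu(\varphi)\big)\to0\quad\text{in probability.}$$
\item The sequence $(Z_n)$ is tight. Each of its limit laws is centered and infinitely divisible, without Gaussian part. Its L\'evy measure $\Pi$ is carried by $]0,\infty[$, and $x^{1/\gamma}\Pi(]x,\infty[)$ is bounded away from $0$ and $\infty$.
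\end{enumerate}
In particular, if $\varphi$ is real and $m(\varphi)\ne\nu(\varphi)$, no normalization of $S_n\varphi$ has a non-degenerate Gaussian limit, even along a subsequence.
\end{thm}

\begin{rem}
We obtain limit laws along subsequences only. Our laminar phases have a discrete scale invariance, and we do not claim that their length has a regularly varying tail. We have not tried to optimize $d_0$ and $r_0$.
\end{rem}

Here is the idea of the proof. We construct a finite system of maps whose $q$-th iterate contains a small copy of the same system. The orbits forming the copy run several times through each map, in different frames, so that the effects of a perturbation cancel. The passage to the copy is then a renormalization operator with an {\em attracting} fixed point. Thus every nearby system contains infinitely many nested copies. An orbit reaches the $k$-th copy with probability of order $q^{-k/\gamma}$, and then needs a time of order at least $q^k$ to get out.

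Several ideas are borrowed from other fields. Self-simulation as a protection against errors is due to G\'acs (1986) for cellular automata; see also Durand, Romashchenko and Shen (2012). Moore (1990) embedded computations in smooth maps. The cancellation of a systematic error by conjugation is the spin echo of Hahn (1950). Its use to produce accurate inverses is close to Sardharwalla, Cubitt, Harrow and Linden (2016) and to Bouland and Giurgic\u a-Tiron (2021).

Section \ref{appl} gives statistical applications. The system is built in Section \ref{system}, and its stability is proved in Section \ref{stab}. The theorems are proved in Section \ref{proofs}. The cancellation of errors is carried out in the Appendix.

\section{Application to the empirical process.}\label{appl}

Let $T\in\mathcal U$ and let $\varphi:\mathcal M\to[0,1]$ be H\"older. Let $F$ and $F_m$ be its distribution functions under $\nu$ and $m$, and put
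$$G_n(t)=\frac1n\sum_{k=1}^n\big(\mathbf 1_{\varphi\circ T^k\le t}-F(t)\big).$$
The map $x\mapsto\mathbf 1_{\varphi(x)\le\cdot}$ is H\"older with values in ${\mathbb L}^2([0,1],dt)$. If $F$ is H\"older, it is also H\"older with values in ${\mathbb L}^2(dF)$. Theorem \ref{limit} therefore gives the following result.

\begin{cor}
Along any subsequence for which $Z_n$ converges in distribution to $Z$:
\begin{enumerate}
\item $n^{1-\gamma}G_n$ converges in distribution in ${\mathbb L}^2([0,1],dt)$ to $(F_m-F)Z$.
\item The Wasserstein distance $\int|G_n|dt$, multiplied by $n^{1-\gamma}$, converges in distribution to $|Z|\int|F_m-F|dt$.
\item If $F$ is H\"older, the Cram\'er-von Mises statistic $\int G_n^2dF$, multiplied by $n^{2-2\gamma}$, converges in distribution to $Z^2\int(F_m-F)^2dF$.
\end{enumerate}
\end{cor}

\section{A system that simulates itself.}\label{system}

\subsection{Gates and systems}

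We use $2d+1$ complex variables, called {\em registers}:
$$x=(u,p_0,\dots,p_{d-1},y_0,\dots,y_{d-1}).$$
The registers $p_0,y_0,p_1,y_1$ are {\em dirty}, and the others are {\em clean}. There is also an auxiliary vector $w$, of any fixed dimension at least $2d+1$. It only serves to make the final map invertible.

The parameters are chosen in the following order: the absolute constants $d$ and $r_0$, a large integer $\lambda$, a large odd integer $M$, and the inverse $\varepsilon$ of a large integer. Last comes a large factorial $\tau$. Put
$$t=1/\tau,\quad N=\tau^\lambda,\quad\kappa=N^{-1/10},\quad h=N^{-40},\quad b=\lceil6\log_2N\rceil,\quad h'=10^{-b-1}h.$$
Until Section \ref{diffeo}, constants may depend on every parameter except $\tau$. A quantity is {\em negligible} if it is $O(N^{-B})$, where $B$ can be made as large as we wish without changing any other exponent of $N$. This is achieved by increasing $M$ and the order $p$ in Lemma \ref{product}.

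Let $\phi_j^s$ be the flow of $x^j\partial$, and let $\sigma(x)=-x$. The {\em gates} are the maps
$$\id,\qquad\sigma,\qquad\phi_0^{\pm t/N},\qquad\phi_j^{\pm\varepsilon}\quad(j=1,2,3),$$
together with two {\em tests}, which are the restrictions of $\id$ to the discs $|Nx\mp2|<1$. The {\em drift} is
$$\Delta(u)=\phi_M^{4/(M-1)}(u)=u(1-4u^{M-1})^{-1/(M-1)}.$$
With $\rho_j=j^{-1/(M-1)}$, we have $\Delta(\rho_j)=\rho_{j-4}$. We take $\varepsilon$ so small that a gate changes $|u|^{1-M}$ by less than $1/2$ when $\rho_{12}\le|u|\le\rho_3$. The drift is negligibly close to $\id$ when $u=O(1/N)$.

A {\em key} is a number $s=h\sum_{j=1}^bs_j10^{-j}$ with $s_j\in\{0,1\}$. A {\em system} is a finite directed graph whose edges are maps of the following two kinds.
\begin{itemize}
\item[-] A {\em plain} edge applies a gate to one register. There are no tests on $u$.
\item[-] A {\em keyed} edge $(\pi,g)$ acts on $p_0$ or on $y_0$ by
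$$s+h'\xi\mapsto\pi(s)+h'g(\xi),\qquad|\xi|<\rho_9.$$
Here $g$ is a gate and $\pi$ is a partial injection of the set of keys.
\end{itemize}
Every edge then applies $\Delta$ to $u$ and sends $w$ to $0$. It is defined on the part of the polydisc of radius $\rho_9$ where its formula makes sense. This domain is a union of polydiscs with disjoint closures, which we call {\em pieces}.

Each vertex has either one outgoing edge or two {\em complementary} ones. Two edges are complementary if they differ only by the choice of a test, or if they are $(\id_E,\id)$ and $(\id_{E^c},\id)$ for a set of keys $E$.

\subsection{Cancellation of errors}\label{cancel}

A {\em move} is a map $v$ acting on each register separately, together with a vector field $E_v$, its {\em error}. One should think of $v\circ(\id+\eta E_v)$ with $\eta^2=0$. Words in the moves are executed from left to right, so that
\begin{equation}\label{cocycle}
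E_{vv'}=E_v+v^*E_{v'}.
\end{equation}
This formula does not mix the components of the errors. The change of coordinates $\id+\eta H$ replaces $E_v$ by
$$E^H_v=E_v+H-v^*H,$$
which also satisfies \eqref{cocycle}. A word is {\em null} if its map is the identity.

Let $\fs_i$ be the space of fields $f\partial_i$ where $f$ is a polynomial of degree at most $2$ in $x_i$. Let $\fw_i\supset\fs_i$ be the space of fields $f\partial_i$ where the odd part of $f$ in $x_i$ has the form $\alpha x_i+\beta x_i^3$. In both cases $f$ may depend on the other registers. The space $\fs_i$ is invariant under M\"obius maps of $x_i$. The space $\fw_i$ is invariant under $\sigma$, $\phi_1^s$ and $\phi_3^s$.

Suppose that the following moves are available.
\begin{itemize}
\item[-] For each clean register, the {\em basic} moves $\sigma$, $\phi_0^{\pm t}$, $\phi_2^{\pm t}$ and $\phi_3^{\pm t}$ on this register.
\item[-] Pairs $e,\bar e$ of mutually inverse {\em external} moves, which fix the clean registers.
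\end{itemize}
Assume that the errors are holomorphic, and are $O(N^{30})$ when the clean registers are bounded. Assume also that, for $i$ clean, the $i$-th component of each error lies in $\fs_i$, except for $\phi_3^{\pm t}$ on register $i$, where it lies in $\fw_i$.

\begin{prop}\label{words}
There is a field $H$ such that each of the following maps is realized, up to a negligible term, by a word whose error $E^H$ has negligible clean components:
\begin{itemize}
\item[-] the flip $\sigma$ on a clean register;
\item[-] a flow $\phi_j^s$ on a clean register, with $j$ fixed and $s$ real and bounded, on a fixed closed disc where the flow exists;
\item[-] an external move.
\end{itemize}
The words do not depend on the errors, and their length is $O(\tau^{C})$, where $C$ depends only on $d$. The $i$-th component of $H$ vanishes for $i$ dirty. For $i$ clean, it is a linear function, of norm $O(\tau^C)$, of the $i$-th components of the errors of the basic moves. Moreover:
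\begin{enumerate}
\item[(a)] Along each word the clean registers stay bounded. The derivative of each prefix in these registers is bounded above and below.
\item[(b)] The word for an external move $e$ has a form that does not depend on $e$. The move $e$ occurs before $\bar e$, and once more than $\bar e$.
\item[(c)] There are words $P^\pm$ realizing $\phi_2^{\pm t}$ on $u$, whose only moves on $u$ are $\phi_2^{\pm t}$, and which satisfy (a). The $u$-component of their error $E^H$ lies in $\fs_u$, and its other clean components are negligible.
\end{enumerate}
\end{prop}

The proof is in the Appendix. We call the words of the first assertion {\em corrected}, and we choose $\lambda$ so that all the lengths are at most $N^{1/100}$.

The basic identity is the following one. For $a>0$ let
$$\Phi_\pm(x)=\pm a+\frac{x}{1\mp3x/(4a)}.$$
A direct computation gives $\Phi_+^*(x\partial)+\Phi_-^*(x\partial)=-x\partial$. Since $X+\sigma^*X$ is a multiple of $x\partial$ for $X\in\fs$, the five maps $\sigma,\Phi_\pm,\sigma\circ\Phi_\pm$ satisfy
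\begin{equation}\label{echo}
\sum\Phi^*X=-X\qquad\text{for all }X\in\fs.
\end{equation}
The {\em echo} of a null word in register $i$ is the concatenation of its five conjugates by these maps. The constant $a$ is taken large compared with the disc under consideration. If the conjugations are made with corrected words, the echo reverses the sign of an error in $\fs_i$.

\subsection{The graph}

Let $\gamma_0\in]1/2,1[$. We now define a system $\cS$. Its keyed edges involve sets $E_j$ and partial injections $\pi_0,\pi_1,\pi_2$, called the {\em tables}. Their contents do not affect the graph, and are specified in Section \ref{blocks}.

A point has {\em state} $s$ and {\em fine coordinates} $x$ if its register $p_0$ equals $s+h'x_{p_0}/N$ and each other register $i$ equals $x_i/N$. A {\em letter} is an operation on the fine coordinates, performed by a path of edges. There are two kinds of letters.

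\medskip\noindent{\em Simple letters.} These are two idle letters $\iota,\iota'$, and the gates on any register. Each is performed by one plain edge, or by the keyed edge $(\id,g)$ if the register is $p_0$. In fine coordinates the gates become $\sigma$, $\phi_0^{\pm t}$, $\phi_1^{\pm\varepsilon}$, $\phi_2^{\pm\varepsilon/N}$, $\phi_3^{\pm\varepsilon/N^2}$, and the tests $|x\mp2|<1$.

Thus a basic move is a repetition of at most $N^2$ gates. By Proposition \ref{words}, applied to a single register with zero errors, any flow $\phi_j^s$ can be performed on any register by $N^{2.01}$ gates. We say that it is performed {\em directly}. A dilation by a power of $N$ takes $O(\log N)$ flows.

Let $\Theta=\phi_1^{1/100}\circ\phi_3^{-c}$, where $c$ is such that $\Theta(2)=2$. In the coordinate $x^{-2}$ this map is an affine contraction. Hence, for some $k=O(\log N)$, the map $\Theta^k$ contracts each disc $|x\mp2|\le1.1$ towards its center by a factor of order $\kappa$. To {\em read} a register means to apply $\Theta^k$, then one of the two tests, then $\Theta^{-k}$.

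\medskip\noindent{\em Long letters.} The keyed edges of $\cS$ will be $(\id,g)$, $(\id_{E_j},\id)$, $(\id_{E_j^c},\id)$ and $(\pi_j^{\pm1},\id)$. For each of these pairs $(\pi,g)$ and each $x\in\{p_1,y_1\}$, there is a letter that applies $(\pi,g)$ to the fine coordinate $x$.

To build it, we first {\em transfer} a key from $x$ to $y$, that is, we pass from $(s+h'\xi,h'\zeta)$ to $(h'\xi,s+h'\zeta)$. Dilate $x$ by $1/h$. Then, for $j=1,\dots,b$, multiply $x$ by $10$, read $4x-2$ to find $s_j$, subtract $s_j$ from $x$, and add $hs_j10^{-j}$ to $y$. The two branches of the graph rejoin after each digit. Finally dilate $x$ by $10h'$.

With $y=y_0$ and all flows performed directly, the long letter is the following path.
\begin{enumerate}
\item Contract every clean register by a factor of order $N^{-20}$, using the gate $\phi_1^{-\varepsilon}$.
\item Dilate $y$ by $h'/N$, transfer the key from $x$ to $y$, and dilate $y$ by $N$. The actual register $y_0$ is now $s+h'\zeta/N$, where $\zeta$ is its initial fine coordinate.
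\item Apply the keyed edge $(\pi,\id)$ to $y_0$. Apply $g$ to $x/h'$; if $g$ is a test, this means reading $Nx/h'$.
\item Undo the dilations of step 2, transferring the new key back to $x$.
\item Undo step 1.
\end{enumerate}
Steps 2 to 4 form the {\em inner part} of the letter. A long letter has at most $N^{2.1}$ edges. Complementary letters share their path up to the branching in step 3.

\medskip\noindent{\em The hub.} An {\em instruction} is a pair of complementary letters, or a letter that has no complement. We number the instructions in binary with $k$ digits, and use $k$ sets $E_1,\dots,E_k$. There are $O(d+k)$ instructions, so this is possible with a constant $k$.

A binary tree of edges $(\id_{E_j},\id)$ and $(\id_{E_j^c},\id)$ on $p_0$ starts from a vertex called the {\em hub}. Each leaf is followed by the paths of the corresponding instruction (an idle one for unused leaves). After the path of a letter comes an edge $(\pi_c,\id)$ on $p_0$, where $c$ is the {\em color} of the letter. The color is $1$ for the second member of a complementary pair, $2$ for $\iota'$, and $0$ otherwise. The paths then merge two at a time through identity edges, and a last identity edge $e_*$ returns to the hub.

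We add identity edges so that the length of a long letter does not depend on the digits, and so that each round trip from the hub has a length divisible by the length $\ell$ of the round trip for $\iota$. Round trips for simple letters have bounded length. Put
$$q=\ell N^3.$$

\medskip\noindent{\em The entry.} Finally, there is an {\em entry vertex} with no incoming edge. From it a path of gates $\phi_1^{\pm\varepsilon}$, of length of order $\log N$, merges with the other paths before $e_*$. This path contracts each register other than $u$ by a factor at most $h'/N^2$. It multiplies $u$ by a factor of order $q^{1/\gamma_0}/N$.

The graph $\cS$ has $O(N^{2.1})$ edges, and each vertex has at most two incoming edges.

\subsection{The blocks and the tables}\label{blocks}

We now choose the tables so that the fine coordinates carry a copy of $\cS$. The registers $p_j,y_j$ of the copy are the fine coordinates $p_{j+1},y_{j+1}$, with indices modulo $d$. Its register $u$ is the fine coordinate $u$.

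To {\em wrap} a word means to contract by a factor of order $1/N$, using $\phi_1^{-\varepsilon}$, all the clean registers on which it does not act, and to undo this at the end. We apply Proposition \ref{words} to the following moves. The basic moves are wrapped repetitions of a gate. The external moves are the long letters, the wrapped flips and direct flows on dirty registers, and the wrapped powers of $\iota$.

We need one more null word, which will expel large values of $u$. Let $c_0$ be a small rational constant, and put
$$K=(P^+)^{c_0\tau}(P^-)^{c_0\tau},\qquad W=K\sigma K\sigma,$$
where $\sigma$ is the corrected flip of $u$. The $u$-component of the error of $W$ is a multiple of $u\partial$, so it is invariant under dilations of $u$. The {\em sweep} consists of a corrected dilation of $u$ by $1/(c_0\rho_8)$, the word $W$, the inverse dilation, and the echo of $W$ in $u$. Its error has negligible clean components for $|u|<\rho_8$. We choose $c_0$ so small that the echo is defined for $|u|\le2$.

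To each edge $e$ of $\cS$ we associate a word $B_e$, its {\em block}, which has five parts.
\begin{enumerate}
\item The sweep.
\item A word for the operation of $e$ on its register. If $e$ is not a plain test, this is a corrected word.

If $e$ is a plain test, we dilate the register by $N$, read it, and dilate back, with corrected flows. The test letter in the middle is a null word, and we modify it as follows. If the tested register is clean, we follow the letter by its echo in the coordinate $(x\mp2)/\kappa$. Then, for each other clean register in turn, we follow the word obtained so far by its echo in that register.
\item The corrected word for $\Delta$.
\item The corrected word for the external pair formed by the wrapped powers $\iota^j$ and $\iota^{j'}$.
\item One idle letter, modified in each clean register in turn as in part 2, but with the echoes placed before it. The blocks of two edges entering the same vertex end with different idle letters.
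\end{enumerate}

A block consists of at most $N^{1/50}$ moves and single letters. For $j=j'=0$ it takes at most $N^{2.2}$ edges. By (b), the powers add $\ell((k+1)j+kj')$ edges, for some $k\le N^{1/100}$. So we can choose $j,j'$ such that every block takes exactly $q$ edges. Also by (b), the blocks of two complementary edges agree until they reach complementary letters.

Replace each edge $e$ of the graph by a path spelling $B_e$, and identify these common prefixes. The new graph has fewer than $2^b$ vertices. Label them by distinct keys, the entry vertex having key $0$. Let $E_j$ be the set of vertices whose outgoing instruction has $j$-th digit $1$. Let $\pi_c$ send a vertex to its successor along a letter of color $c$. It is injective, by part 5. This completes the definition of $\cS$.

For a vertex $v$ of $\cS$, let $\psi_v(x)$ be the point at the hub whose state is the key of $v$ and which carries the point $x$ of the copy. By construction we have the following two properties, on a neighborhood of each closed piece of an edge $e$ from $v$ to $v'$.
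\begin{itemize}
\item[(S1)] The orbit of $\psi_v(x)$ runs through a fixed sequence of $q$ pieces, ending with $e_*$. It arrives at $\psi_{v'}(e(x))$, up to a negligible term. The derivatives of all partial compositions are bounded by an absolute power of $N$.
\item[(S2)] At each step, the orbit is within $O(\kappa)$ of the center of the current piece, when this piece is rescaled to the unit polydisc.
\end{itemize}
For (S2), note that the fine coordinates stay bounded, which gives $O(1/N)$, except at tests, where $\Theta^k$ gives $O(\kappa)$.

\section{Stability under perturbations.}\label{stab}

\subsection{The renormalization operator}

Let $\mathcal B$ be the space of families $\delta=(\delta_e)$ of bounded holomorphic maps on the domains of the edges, with the supremum norm. Let $\cS+\delta$ be the system with edges $e+\delta_e$, and write $\delta^i$ for the component in register $i$. Define
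$$\osc\delta^i=\sup|\delta^i_e(s+h'\xi,\cdot)-\delta^i_e(s'+h'\xi,\cdot)|,$$
where $e$ ranges over the keyed edges on $p_0$ and $s,s'$ over their keys.

For each letter, fix a state at which it is used. Define its {\em reference error} as the first variation in $\delta$ of its round trip at this state, in fine coordinates and with $w=0$. By \eqref{cocycle}, this defines the reference error of each move.

Let $i$ be clean and $\|\delta^i\|\le1$. An edge that is not a test on $i$ contributes a field $Nf(x/N)\partial_i$ with $f$ bounded. For each $k$, this is a polynomial of degree $k$ in $x_i$ plus $O(N^{-k}|x_i|^{k+1})$. Use $k=3$ for the move $\phi_3^{\pm t}$ on $i$, which has $O(N^2)$ edges. Use $k=2$ for all other moves. In these, either there are $O(N)$ edges, or $x_i=O(1/N)$ during all but $O(\log N)$ of at most $q$ edges. We obtain
\begin{equation}\label{split}
\text{reference error of a move}=\text{main part}+O(1/N)
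\end{equation}
in component $i$, where the main parts satisfy the assumptions of Proposition \ref{words}. Let $H=H(\delta)$ be the field given by that proposition. Its $i$-th component is $O(N^5)\|\delta^i\|$.

Define the charts
$$\Psi_v(x,w)=\big(\psi_v(x+H(x)),\ hw+\delta^w_{e_*}(\psi_v(x),0)\big).$$
For each edge $e$ from $v$ to $v'$, compose the $q$ edges of $\cS+\delta$ prescribed by (S1), and read the result in the charts $\Psi_v$ and $\Psi_{v'}$. This gives a new system $\cS+\cR(\delta)$.

All pieces have radii at least $N^{-70}$. So, by (S1) and (S2), there is an absolute constant $C_1$ such that $\cR$ is holomorphic and bounded by $1$ on the ball $\|\delta\|\le N^{-C_1}$. It preserves real maps, and $\cR(0)$ is negligible. Let $\cL=D\cR(0)$, so that $\|\cL\|\le N^{C_1}$.

The edges of $\cS$ do not depend on $w$, and every block ends with $e_*$. Hence the $w$-component of $\cL\delta$ is negligible, by the choice of $\Psi_v$. If $i'$ is the register of the copy carried by $i$, then $(\cL\delta)^{i'}$ depends only on $\delta^i$.

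\begin{lem}\label{linear}
If $i$ is clean, then
$$\|(\cL\delta)^{i'}\|\le N^{-1/6}\|\delta^i\|+N^6\osc\delta^i,\qquad\osc(\cL\delta)^{i'}\le N^{-14}\|\delta^i\|.$$
\end{lem}

\begin{proof}
Let $\|\delta^i\|=1$. We must estimate the error $E^H$ of a block.

We first replace the error of each letter by its reference error. An edge that is not keyed on $p_0$ is holomorphic on a disc of radius $\rho_9$ in $p_0$, and is used only where $|p_0|\le h$. By Cauchy's estimate, changing the state changes $\delta^i$ by $O(h)$. The same holds, for all edges, when $w$ is replaced by $0$. There are $q$ edges, and each contribution is amplified by at most $N^{22}$. The total is $O(N^{-15})$.

The keyed edges on $p_0$ lie outside the long letters. Their contributions are amplified by only $O(N^2)$, so changing the state in them costs $O(N^5)\osc\delta^i$.

With the reference errors, the main parts cancel, by Proposition \ref{words} and \eqref{echo}. The remainders in \eqref{split} add up to $O(N^{1/50-1})$, and single letters are treated in the same way. There remains a test on register $i$ itself. Its error is $O(N)$ on $|x\mp2|<1$, so it lies in $\fs_i$ up to $O(N\kappa^3)$ where it is used. The echo cancels the part in $\fs_i$. The derivative from the start of the block is of order $N\kappa$, so the remainder contributes $O(\kappa^2)$. This proves the first inequality.

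Now consider the block of a keyed edge on the register $p_0$ of the copy. It is the same word for all keys, and the key is held in the fine coordinate $p_1$. Outside the inner parts of the long letters, changing the key moves $p_1$ by $O(h)$ and the other registers negligibly. By Cauchy's estimate, the contributions of these edges and of $H$ change by $O(N^{-15})$.

In the inner parts, $x_i=O(N^{-20})$ and there is no keyed edge on $p_0$. Their contribution is therefore that of a reference error in $\fs_i$, up to $O(N^{-15})$. This reference error depends on the key. But it cancels for each key, by Proposition \ref{words} applied with all other errors equal to zero.
\end{proof}

\begin{prop}\label{fixed}
For suitable parameters, $\cR$ has a negligible fixed point $\delta_*$, and is a contraction near $\delta_*$ for an equivalent norm. On each piece, the edges of $\cS_*=\cS+\delta_*$ act on each register separately, do not depend on $w$, and send $w$ to $0$.
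\end{prop}

\begin{proof}
Follow one component under the iterates of $\cL$. Let $a_k$ be its norm after $k$ consecutive steps in clean registers, with $a_0=1$. Lemma \ref{linear} gives $a_1\le3N^6$ and
$$a_{k+1}\le N^{-1/6}a_k+N^{-8}a_{k-1}.$$
Hence $a_k\le N^7(2N^{-1/6})^k$. In $d$ steps, a component is dirty at most twice, and has at most two runs of clean steps. Therefore, up to a negligible term,
$$\|\cL^d\|\le N^{2C_1+14}(2N^{-1/6})^{d-2}.$$
We take $d\ge12C_1+100$, so that $\|\cL^d\|\le1/2$.

Then $\cL$ contracts the norm $\sum_{k<d}2^{k/d}\|\cL^k\delta\|$ by the factor $2^{-1/d}$. By Cauchy's estimate, $\cR$ is a contraction for this norm on a ball of radius $N^{-C_2}$, where $C_2$ depends only on $d$ and $C_1$. Since $\cR(0)$ is negligible, this ball is invariant and contains a negligible fixed point. The real systems with the stated product form make up a closed set, which contains $\cS$ and is invariant under $\cR$.
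\end{proof}

\subsection{Finitely differentiable perturbations}

We now restrict the edges to the closed real parts of their pieces. We rescale each piece to unit size when taking derivatives.

\begin{prop}\label{smooth}
There is an absolute constant $r_0$ with the following property. Every system $\cS_0$ close enough to $\cS_*$ in $C^{r_0}$ has an infinite sequence of renormalizations $\cS_k$. Each edge of $\cS_{k+1}$ is the composition of $q$ edges of $\cS_k$ prescribed by (S1), read in charts $\Psi_v^{(k)}$. The systems and the charts stay uniformly close to those of $\cS_*$, and converge to them exponentially fast in $C^{r_0}$.
\end{prop}

\begin{proof}
Write $\cS_k=\cS+\delta+\omega$, with $\delta\in\mathcal B$ close to $\delta_*$ and $\omega$ small in $C^{r_0}$. On each piece, move the Taylor polynomial of degree $r_0-1$ of $\omega$ at the center into $\delta$. This changes $\delta$ by $O(\|\omega\|)$. Renormalize with the charts of the new $\delta$, and write the result as $\cS+\cR(\delta)+\omega'$.

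Let $g_j$ be the composition of the chart with the first $j$ edges, as a map between rescaled pieces. By (S2) and Cauchy's estimate, $g_j$ has $C^{r_0}$ norm $O(\kappa)$ when $\omega=0$. By continuity, the same is true for $\omega$ small. Since $\omega$ now vanishes to order $r_0$ at the centers, the chain rule gives
$$\|\omega\circ g_j\|_{C^{r_0}}=O(\kappa^{r_0})\|\omega\|_{C^{r_0}}.$$
By telescoping, $\omega'$ is a sum of $q$ such terms. Each is multiplied by an averaged derivative of the remaining holomorphic edges. These factors have $C^{r_0}$ norm $O(N^{C_3})$, with $C_3$ absolute, again by Cauchy's estimate and continuity.

For $r_0>10(C_3+4)$ we get $\|\omega'\|\le\|\omega\|/2$. So $\omega$ decays exponentially, and Proposition \ref{fixed} gives the result.
\end{proof}

We call $\cS_k$ the system of {\em level} $k$. An edge of level $k$ lasts $q^k$ steps of $\cS_0$. The maps $g_j$ above are contractions with ratio $O(\kappa)$. Hence, during these $q^k$ steps,
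\begin{equation}\label{lip}
\text{the position at level $0$ is a $2^{-k}$-Lipschitz function of the point of level $k$,}
\end{equation}
in rescaled coordinates.

\section{Proof of Theorems \ref{main} and \ref{limit}.}\label{proofs}

\subsection{Leaving a level}

The next lemma shows that an orbit which leaves the domain of the copy in the direction $u$ soon leaves the domain of the original, and is expanded on the way. It concerns only the register $u$ of $\cS_*$.

\begin{lem}\label{exit}
Start from a real $u=\xi/N$ with $|\xi|\ge\rho_{11}$ and $|u|\le\rho_9$, and apply the edges of two successive blocks. Then $|u|$ exceeds $\rho_9$ before the end. If moreover $|\xi|\le\rho_5$, then $|du/d\xi|\ge N^{1/2}$ at every time, up to this exit, at which $|u|\ge1/2$.
\end{lem}

\begin{proof}
We first study one of the two dilated words $K$ of a sweep. Suppose that the fine value of $u$, before the dilation, is $\xi$ with $\rho_{12}\le|\xi|\le1$. If $\xi<0$, then $u$ stays $O(1/N)$ and $K$ acts as the identity, up to a negligible term.

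Let $\xi>0$. Put $v=1/u$, and let $\hat v\le v$ be $v$ corrected by the current wrapping factor. Initially $\hat v=c_0N\rho_8/\xi$. The gates only translate $\hat v$. Their total effect is $-c_0N$ in the middle of $K$, and $0$ at the end.

The drift sends $v$ to $D(v)=(v^{M-1}-4)^{1/(M-1)}$, and
$$D'(v)=(v/D(v))^{M-2}\ge\exp\big((v-D(v))/v\big).$$
Let $\Lambda$ be the total decrease of $\hat v$ caused by the drift so far. The steps with $v\ge N^{1/2}$ contribute a negligible amount to $\Lambda$. The effect of $\delta_*$ at each step is negligible too. Hence the derivative of $\hat v$ with respect to its initial value is at least $\frac12\exp(\Lambda N^{-1/2})$.

It follows that $|du/d\xi|\ge cN$ whenever $|u|\ge1/2$ during $K$. If the orbit does not exit during $K$, then $\hat v$ stays positive, so $\xi\le\rho_8+o(1)$. There are then two cases.
\begin{itemize}
\item[(A)] $\Lambda\le N^{3/4}$. Then $K$ changes $\xi$ by $o(1)$, and its derivative is bounded below.
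\item[(B)] $\Lambda>N^{3/4}$. Then the derivative of $K$ is at least $\exp(N^{1/5})$.
\end{itemize}

Now let $|\xi|=\rho_{11}$. During the first block $u$ stays $O(1/N)$, and the block ends with $|\xi|\ge\rho_{7.6}>\rho_8$. In the second sweep, one of the two words $K$ is entered with $\xi>0$, and the orbit exits. The orbit of $0$ stays $O(1/N)$ and all the maps are monotone. So the points with larger $|\xi|$ exit no later. This proves the first assertion.

Let $\rho_{11}\le|\xi|\le\rho_5$. As long as (B) has not occurred, all the words other than the dilated $K$ are used on discs where they are accurate. During these words $u=O(1/N)$, and their derivatives are bounded below. So the second assertion holds up to the first occurrence of (B).

After (B), it suffices to show that every initial segment of a move has derivative at least $N^{-21}$, since only $2N^{1/50}$ moves and single letters remain. If the gates on $u$ are affine, this follows from $\Delta'\ge1$. Otherwise the move repeats $g=\phi_j^{\pm\varepsilon}$, with $j=2$ or $3$. If it starts with $|u|\le N^{-3}$, its derivative is close to $1$. If not, use
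$$g'(u)=(g(u)/u)^j,\qquad\Delta'(u)\ge(\Delta(u)/u)^j.$$
The derivative is then at least $\frac12(u_{\rm end}/u_{\rm start})^j$. This ratio is at least $c/N$, because the drift only increases $|u|$.
\end{proof}

\subsection{The diffeomorphisms}\label{diffeo}

From now on $N$ is fixed, and constants may depend on it.

Take a solid cylinder $Y\subset\mathbb R^{2d+1}$ with end faces $Y_-$ and $Y_+$. Attach a tube $I$ by both of its ends to $Y_-$, and a tube $J$ by both of its ends to $Y_+$. This is a thickened train track, as in the Plykin attractor; this shape is needed because some edges reverse $u$. It has transversal coordinates $z$, and a longitudinal coordinate which is defined locally up to isometry. A path is {\em legal} if its longitudinal speed never vanishes. We orient $Y$ from $Y_-$ to $Y_+$, and denote reversal by a bar.

In $I$, the longitudinal coordinate is $u\in[-1,1]$. In the transversal ball of $I$ we place side by side, for each vertex of $\cS$, a copy of the space of the other registers. We define a smooth map $f$ as follows.
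\begin{itemize}
\item[-] On a neighborhood of $Y\cup J$, the map $f$ depends only on the longitudinal coordinate. It sends $Y$ along a legal path $(J\bar YIY)^k$, and $J$ along a legal path $(J\bar YIY)^k\bar J$, with speed at least $A$. The constant $A$ is large, and $k$ is chosen accordingly. These paths cross $I$ at the center of the entry vertex.
\item[-] On each real piece, $f$ is the corresponding edge of $\cS_*$. We extend it from $|u|\le\rho_9$ to $|u|\le1$, so that $u\mapsto f(z,u)$ is a legal path $\bar YIY$ matching the first definition at both ends. The longitudinal coordinate of this path does not depend on $z$ within the piece. Its transversal coordinate is constant while it is in $I$, and it is in the interior of $Y$ for $\rho_8\le|u|<1$.
\end{itemize}
Extend $f$ smoothly to $\mathbb R^{2d+1}$. Write $w=(w_1,w_2)$ with $w_1\in\mathbb R^{2d+1}$. For $\beta>0$,
$$(x,w_1,w_2)\mapsto(f(x)+\beta w_1,-\beta x,\beta w_2)$$
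is an orientation-preserving diffeomorphism of Euclidean space. It tends to $(f(x),0)$ as $\beta\to0$. By the disc theorem, its restriction to a large ball extends to a diffeomorphism of any manifold of the same dimension. So we may take $d_0=4d+2$.

Let $\mathcal U$ be the set of diffeomorphisms that are sufficiently $C^{r_0}$-close to $(f(x),0)$ on this ball. It is open and non-empty. From now on we include $w$ in the transversal variable $z$.

Fix $T\in\mathcal U$. Its restriction to the pieces is a system $\cS_0$ to which Proposition \ref{smooth} applies. The face $Y_+$ is the local stable manifold of a hyperbolic fixed point of $(f,0)$, and $Y_-$ is mapped into it. We replace these faces by their continuations for $T$, and keep the notations $Y,I,J$.

\subsection{The return map}

Let $R$ be the first return time to $Y$. We describe an orbit during one passage through $I$.

\medskip\noindent{\em Ascents.} Suppose that the orbit is at the entry vertex of level $k$, with $z$ small and $|u|\le\rho_{10}$. It follows the entry path. If it reaches the hub at a point which represents the entry vertex of level $k+1$ with $|u|\le\rho_{10}$, we pass to level $k+1$.

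For $\cS_*$, this ascent is a product map which contracts $z$ by a factor at most $1/2$. Its $u$-component is negligibly close to a dilation by a factor of order $q^{1/\gamma_0}$. Let $\mu$ be the derivative of this component at its fixed point, and define
$$\alpha=\frac1\gamma=\frac{\log\mu}{\log q}.$$
This number does not depend on $T$, and $\gamma\to\gamma_0$ as $N\to\infty$.

\medskip\noindent{\em The turn.} Let $k$ be the last level reached. Either $|u|$ exceeds $\rho_{10}$ on the entry path, or the orbit reaches the hub with $|Nu|\ge\rho_{11}$. In the second case, Lemma \ref{exit} shows that $|u|$ exceeds $\rho_{10}$ within two blocks.

Stop at the first such time. Then $\rho_{10}<|u|\le\rho_5$. Moreover, under the transversal part of $\cS_*$, the point $z$ and its next two images lie in pieces shrunk by one half. We call these three pieces a {\em window}. We give a transversal vector the maximum of the rescaled norms of its three successive images.

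\medskip\noindent{\em Descents.} Read the stopped point at level $k-1$. Its transversal coordinate follows the three blocks of the window. By Lemma \ref{exit}, $|u|$ exceeds $\rho_{10}$ during the first two blocks. Stop again. By (S2) we have a new window.

For $\cS_*$, this descent is a product map. It expands $u$ by at least $N^{1/2}$, by Lemma \ref{exit}. It contracts the window norm by a factor $O(\kappa)\le1/2$, by (S2) and Cauchy's estimate. We repeat this down to level $0$, after which the orbit is in $Y$ within two steps.

\medskip
Each of these transitions involves a bounded number of edges of a single level, and there is a margin between $\rho_{10}$ and $\rho_9$. By Proposition \ref{smooth}, the description therefore holds for $T$, at all levels at once, if $\mathcal U$ is small enough.

\begin{prop}\label{tower}
The map $T^R$ is defined almost everywhere on $Y$. It is uniformly hyperbolic, with one unstable direction and bounded distortion, and each of its countably many branches crosses $Y$ completely. For $x,y$ in the same branch and $j<R$,
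\begin{equation}\label{inter}
\mathrm{dist}(T^jx,T^jy)\le C\big(\mathrm{dist}(x,y)+\mathrm{dist}(T^Rx,T^Ry)\big).
\end{equation}
Some branch has $R=1$. On each unstable curve crossing $Y$, the set $\{R>n\}$ has length $\asymp n^{-\alpha}$.
\end{prop}

\begin{proof}
A return consists of one step from $Y$, some steps from $J$, and at most one passage through $I$. This passage is made of ascents, a turn, descents, and at most two final steps.

Each of these maps is $C^2$-close to one of finitely many maps whose longitudinal component does not depend on $z$ and has non-zero derivative. Except for the turn and the final steps, they expand the longitudinal direction by at least $2$, and contract the transversal ones by at least $2$. The exceptional maps have bounded derivatives, and their longitudinal derivatives are bounded below independently of $A$. They are compensated by the first step, whose expansion is at least $A/2$ and whose transversal derivative is as small as we wish.

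So, for $A$ large and then $\mathcal U$ small, the usual cone estimates apply along the composition. Unstable curves keep a bounded slope and curvature, and lengths on them decrease geometrically backwards. Stable vectors decrease geometrically forwards. This gives hyperbolicity and bounded distortion. Together with \eqref{lip}, it also gives \eqref{inter}.

On an unstable curve crossing $Y$, an endpoint of a component of $\{R=n\}$ meets $Y_-\cup Y_+$ by time $n$, and remains in $Y_+$ afterwards. Hence the image of this component crosses $Y$. The path $f(Y)$ crosses $Y$, so some branch has $R=1$.

On a curve crossing the entry vertex, the points that reach level $k$ form an interval, which the ascents map onto $|u|\le\rho_{10}$. The ascents converge exponentially to that of $\cS_*$. So this interval has length $\asymp\mu^{-k}=q^{-\alpha k}$. A passage whose last level is $k$ lasts a time $\asymp q^k$. Finally, the number of steps from $J$ has an exponential tail, by bounded distortion. This proves the last assertion, and shows that almost every point returns.
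\end{proof}

We use the following standard consequences of such a structure (Young (1998, 1999)). The map $T^R$ has an SRB measure $\nu_Y$. Under $\nu_Y$ the successive branches form a Gibbs-Markov process, which is exponentially $\psi$-mixing, and $\nu_Y(R>n)\asymp n^{-\alpha}$. Since $\bar R=\nu_Y(R)<\infty$ and some branch has $R=1$, spreading $\nu_Y$ along the excursions gives a mixing physical SRB measure $\nu$.

Under \eqref{inter}, a tail $O(n^{-\alpha})$ implies that H\"older correlations are $O(n^{1-\alpha})$; see Theorem 2.10 in Korepanov, Kosloff and Melbourne (2016). This is Item 1 of Theorem \ref{main}.

\subsection{The laminar measure and the variance}

\begin{lem}\label{laminar}
There is an invariant probability $m$, carried by $I$, with the following property. For each Hilbert-valued H\"older function $\varphi$ there is $c>0$ such that, along any orbit segment of length $n$ within one passage through $I$,
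$$\|S_n\varphi-n\,m(\varphi)\|\le Cn^{1-c}.$$
\end{lem}

\begin{proof}
By (S1), each piece determines a word of $q$ pieces, and all these words contain $e_*$. So the stochastic matrix of this substitution has a positive column. The frequencies of the pieces of level $k$ within an edge of level $2k$ are therefore exponentially close to a fixed vector.

By \eqref{lip}, the average of $\varphi$ along an edge of level $k$ is determined by its piece, up to an exponentially small term. Hence there are $\vartheta<1$ and vectors $m_k$ such that the average of $\varphi$ along any edge of level at least $2k$ is $m_k+O(\vartheta^k)$. The $m_k$ converge exponentially, and their limits define an invariant probability $m$.

Apart from $O(q^{k})$ steps at each end, a passage is a concatenation of edges of level $k$. It remains to choose $q^k\asymp\sqrt n$.
\end{proof}

Since $\nu(Y)>0$, we have $m\ne\nu$. The set of points whose next $n$ iterates belong to one passage has $\nu$-measure $\asymp n^{1-\alpha}$. On this set, $S_n\varphi-n\nu(\varphi)\sim n(m(\varphi)-\nu(\varphi))$. Thus $\mathrm{Var}_\nu(S_n\varphi)\ge cn^{3-\alpha}$ if $m(\varphi)\ne\nu(\varphi)$. The upper bound follows from Item 1. Theorem \ref{main} is proved.

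\subsection{Proof of Theorem \ref{limit}}

Let $R_1,R_2,\dots$ be the lengths of the successive complete excursions from $Y$. Put
$$k_n=[n/\bar R],\qquad Z_n=n^{-\gamma}\sum_{j=1}^{k_n}(R_j-\bar R).$$
On $Y$, define $\chi$ by
$$\sum_{j<R}\big(\varphi\circ T^j-\nu(\varphi)\big)=(R-\bar R)\big(m(\varphi)-\nu(\varphi)\big)+\chi.$$
Then $\nu_Y(\chi)=0$. By Lemma \ref{laminar}, $\|\chi\|\le CV$, where $V$ is the sum of $R^{1-c}$ and of the number of steps from $J$.

If two points follow the same branches from time $-j$ to time $j$, then by \eqref{inter} their values of $\chi$ differ by at most
$$C\min(V,R\vartheta^j)\le CV^{1-s}R^s\vartheta^{sj},\qquad0<s<1.$$
For small $s$, the function $V^{1-s}R^s$ is in ${\mathbb L}^p$ for some $p\in]\alpha,2]$. So $\chi$ is exponentially well approximated in ${\mathbb L}^p$ by functions of finitely many branches. By $\psi$-mixing and Gordin's decomposition, it is the sum of a martingale difference and a coboundary in ${\mathbb L}^p$. The maximum of its first $n$ partial sums is therefore $O(n^{1/p})=o(n^\gamma)$ in ${\mathbb L}^p$.

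The same decomposition in ${\mathbb L}^2$, applied to $R$ truncated at $x$, gives
$$\nu_Y\Big(\max_{j\le k}\Big|\sum_{i\le j}(R_i-\bar R)\Big|>x\Big)\le Ckx^{-\alpha}.$$
The number of excursions completed by time $n$ is $k_n+o(n)$ almost surely. By this inequality, it can be replaced by $k_n$ at a cost $o(n^\gamma)$ in probability. The two incomplete excursions have tight lengths, by stationarity. These estimates pass from $\nu_Y$ to $\nu$, because the law of the first return point is absolutely continuous with respect to $\nu_Y$. Item 1 follows.

The function $R$ is integrable and constant on branches. So the transfer operator of the Gibbs-Markov process, twisted by $e^{isR}$, is an $O(s)$ perturbation of an operator with a spectral gap. Its leading eigenvalue is $\nu_Y(e^{isR})+O(s^2)$; see Aaronson and Denker (2001). Since $k_nn^{-2\gamma}\to0$, the sequence $Z_n$ has the same limit laws as if the $R_j$ were independent.

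For independent variables, we have $k_n\nu_Y(R>xn^\gamma)\asymp x^{-\alpha}$. The total variance of the terms $n^{-\gamma}R_j$ truncated at $x$ is $O(x^{2-\alpha})$. By Helly's theorem and the classical limit theorem for triangular arrays, every subsequence has a further subsequence along which
$$\mathbb E(e^{isZ_n})\to\exp\int_0^\infty(e^{isx}-1-isx)\,\Pi(dx),$$
with $\Pi$ as stated. This is Item 2. The last assertion follows from the convergence of types.

\section{Appendix}

Throughout, identities between words and between errors are understood up to negligible terms. An {\em exact inverse} of a word $v$ is a word $v^{-1}$ such that $vv^{-1}$ is null and has zero error in the component under study.

\subsection{A product formula}

We consider words acting on one register, the other registers being parameters. We identify a word $v$ with $v\circ(\id+\eta E_v)$, where $\eta^2=0$.

\begin{lem}\label{product}
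Let $v_j=\exp t(X_j+\eta Y_j)$ be finitely many words with exact inverses. Here the $X_j$ are fixed polynomial fields, and the $Y_j$ are bounded by a fixed power of $N$ on a large disc.
\begin{enumerate}
\item Let $L$ be a Lie polynomial with rational coefficients. For some fixed integer $k_0\geq1$, the map $\exp(k_0tL(X+\eta Y))$ is a word of length $O(\tau)$ in the $v_j^{\pm1}$. Hence $\exp L(X+\eta Y)$ is a word of length $O(\tau^2)$.
\item Suppose that the $Y_j$ vanish, and that the $X_j$ include non-zero integer multiples of $\partial,x\partial,x^2\partial$. Then $\phi_j^s$ is a word of length $O(\tau^2)$, for $j\le2$ and $s$ real and bounded. If a multiple of $x^3\partial$ is also included, this holds for every $j$.
\end{enumerate}
\end{lem}

\begin{proof}
Consider the free nilpotent group of class $p$, as a lattice in its Malcev completion. Let $\Lambda=\sum\Lambda_k$, where $\Lambda_k$ is a homogeneous Lie polynomial of degree $k$. Suppose that the coefficients of $\Lambda_k$ are $O(Q^k)$ and are multiples of a suitable fixed integer. Then $\exp\Lambda$ belongs to the lattice (Corwin and Greenleaf (1990), Section 5.4), and its word length is $O(Q)$ (Guivarc'h (1973)).

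Substitute $\exp\zeta(X_j+\eta Y_j)$ for the generators. The resulting word and $\exp\sum\zeta^k\Lambda_k(X+\eta Y)$ are holomorphic for $|\zeta|\le c/Q$, and agree to order $p$ at $\zeta=0$. By the Schwarz lemma, they differ at $\zeta=t$ by $O((tQ)^{p+1}(1+\|Y\|))$. If $Q=\tau^{1-1/k_1}$ with $k_1$ fixed, this is negligible for $p$ large.

For Item 1, let $L=\sum_{k\le k_1}L_k$ and take $\Lambda=k_0\sum\tau^{k-1}L_k$.

For Item 2, the field $x^j\partial$ equals $L_k(X)$ for a homogeneous rational $L_k$ of each degree $k\ge k_1$, with some $k_1\geq2$. Indeed, brackets with $x\partial$ raise the degree at will. Write
$$st=\sum_{k=k_1}^pa_kt^k+O(t^p),$$
with sufficiently divisible integers $a_{k_1}=O(\tau^{k_1-1})$ and $a_k=O(\tau)$ for $k>k_1$. Take $\Lambda=\sum a_kL_k$, and repeat the word $\tau$ times.
\end{proof}

Suppose that a word has map $\exp(tX)$ and error $E$. Suppose also that $X,E\in\fs$, or that $X=x^3\partial$ and $E\in\fw$. Then the word has the form required in the lemma, with $Y$ in the same space as $E$. Indeed, we can solve $E=\int_0^t\exp(sX)^*Y\,ds$ by a truncated power series in $t\,\mathrm{ad}X$.

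\subsection{Proof of Proposition \ref{words}}

We first treat one clean register $x=x_i$, looking only at the $i$-th components of the errors.

\medskip\noindent{\em Step 1: exact inverses.} Write the five maps of \eqref{echo} as words in the basic moves, and use their formal inverses to conjugate. For a null word $v$ with error in $\fs$, let $v^\flat$ be the echo obtained in this way. Let $o$ be the echo of the empty word. It is null, and $E_o\in\fs$. By \eqref{cocycle} and \eqref{echo},
$$E_{v^\flat}=-E_v+E_o.$$
Therefore $v^\sharp=(vo)^\flat$ has error $-E_v$. These words are well defined near $0$, because the poles of $\Phi_\pm$ are at $\pm4a/3$, so that $o$ is defined near $\pm a$.

Let $v$ be a move other than $\phi_3^{\pm t}$ on $x$, and let $\bar v$ be its formal inverse. Then $\bar v(v\bar v)^\sharp$ is an exact inverse of $v$.

\medskip\noindent{\em Step 2: M\"obius flows.} The moves $\phi_0^t$ and $\phi_2^t$ have generators $\partial+\eta Y_0$ and $x^2\partial+\eta Y_2$, with $Y_0,Y_2\in\fs\simeq\mathfrak{sl}_2$. Let $L$ be a rational Lie polynomial vanishing at $(\partial,x^2\partial)$. At these generators it takes a value $\eta\,dL(Y_0,Y_2)$, where $dL:\fs^2\to\fs$ is linear.

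The maps $dL$ form a vector space which is stable under composition with $\mathrm{ad}\,\fs$. By Burnside's theorem, it is stable under composition with all rational endomorphisms of $\fs$. It therefore contains every rational linear map vanishing on the common kernel of the $dL$. This kernel consists of the pairs that extend to a derivation of $\mathfrak{sl}_2$, that is, of the pairs $([H,\partial],[H,x^2\partial])$.

Choose a rational projection onto this kernel. It associates an element $H\in\fs$ to $(Y_0,Y_2)$. Then $\partial+\eta[H,\partial]$ and $x^2\partial+\eta[H,x^2\partial]$ are Lie polynomials in the two generators. After the change of coordinates given by $\pm H$, they have no error.

From now on we use these coordinates. The assumptions on the errors of the moves remain true. Lemma \ref{product} gives words without error for all the flows $\phi_j^s$, $j\le2$.

\medskip\noindent{\em Step 3: the flip, and the moves that fix $x$.} Let $e$ be such a move, with error $E\in\fs$. Conjugate the words of Step 2 by $e$, using its exact inverse. We obtain the generators $X_j\pm\eta[X_j,E]$, where $(X_j)$ is a rational basis of $\fs$. The generators $X_j$ themselves are also available.

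If $(X^j)$ is the dual basis for the Killing form, then
$$\sum_j[X^j,[X_j,E]]=E.$$
So $-\eta E$ is a Lie polynomial in the available generators. Lemma \ref{product} gives a null word with error $-E$, which we place before $e$.

\medskip\noindent{\em Step 4: an exact inverse for $\phi_3^t$.} Let $s=5/(12a^2)$. Consider the five maps
$$\id,\qquad\phi_0^{a}\circ\phi_3^s,\qquad\phi_0^{-a}\circ\phi_3^s,\qquad\phi_3^{-s},\qquad\phi_3^{-s},$$
together with the same maps followed by $\sigma$. For $X\in\fw$, write $X+\sigma^*X=(\alpha x+\beta x^3)\partial$. We have $(\phi_3^s)^*(x\partial)=(x-2sx^3)\partial$. So the sum of the ten pull-backs of $X$ is a combination of $x\partial$ and $x^3\partial$, and the coefficient of $x^3\partial$ is
$$\beta+\big(2\beta-4s(\alpha+3a^2\beta)\big)+2(\beta+2s\alpha)=0.$$

Let $v^\natural$ be the concatenation of the conjugates of a null word $v$ by the nine maps other than $\id$. We use the words of Steps 2 and 3 for translations and flips, and basic moves for $\phi_3^{\pm s}$. Let $o'$ be the result for the empty word. Its error lies in $\fw$, and it is defined near $\pm a$ because $2sa^2<1$. If $E_v\in\fw$, then
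$$E_{v^\natural}\equiv-E_v+E_{o'}\pmod{\fs}.$$

Take $v=\phi_3^t\phi_3^{-t}$. The null word $v'=v(vo')^\natural$ has its error in $\fs$. Hence $v'v'^\sharp$ has no error, where $\sharp$ is taken with a much smaller value of $a$. Removing the first move from $v'v'^\sharp$ gives an exact inverse of $\phi_3^t$.

\medskip\noindent{\em Step 5: the other flows.} The move $\phi_3^t$ has a generator $U=x^3\partial+\eta Y$ with $Y\in\fw$. Conjugating by the flip of Step 3, we also have $\sigma^*U$. For some $\beta$,
$$U_1=\tfrac14[x\partial,U+\sigma^*U]=(1+\eta\beta)x^3\partial.$$
Since $[\partial,[U_1,[\partial,U_1]]]=-12(1+2\eta\beta)x^3\partial$, we get
$$2U_1+\tfrac1{12}[\partial,[U_1,[\partial,U_1]]]=x^3\partial.$$
This generator has no error. Lemma \ref{product} now gives all the flows $\phi_j^s$.

\medskip\noindent{\em Step 6: all the clean registers.} We treat the clean registers one after the other, ending with $u$. After treating register $i$, we replace each move that fixes $x_i$ by its word from Step 3. We also add, as new external moves, the words just obtained for the flip and the flows of $x_i$, with their inverses.

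The new moves have no error in the registers already treated. For a register $j$ not yet treated, each new move is a word in one old move, its formal inverse, and moves that fix $x_j$. By the invariance properties of $\fs_j$ and $\fw_j$, the assumptions on the $j$-th components still hold. So the induction continues.

Each register multiplies the lengths by $O(\tau^C)$ with $C$ absolute, and contributes one component of $H$. Property (a) holds because every prefix is a composition of a bounded number of bounded frames, partial flows and maps close to the identity. Property (b) follows from the form of Step 3. The words $P^\pm$ of (c) are the moves $\phi_2^{\pm t}$ on $u$, as they stand just before $u$ is treated. This completes the proof.

\begin{thebibliography}{99}
\bibitem{} Aaronson, J. and Denker, M. (2001). Local limit theorems for partial sums of stationary sequences generated by Gibbs-Markov maps. {\em Stoch. Dyn.} 1.
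\bibitem{} Alves, J. F. and Pinheiro, V. (2008). Slow rates of mixing for dynamical systems with hyperbolic structures. {\em J. Stat. Phys.} 131.
\bibitem{} B\'alint, P. and Gou\"ezel, S. (2006). Limit theorems in the stadium billiard. {\em Comm. Math. Phys.} 263.
\bibitem{} Bouland, A. and Giurgic\u a-Tiron, T. (2021). Efficient universal quantum compilation: an inverse-free Solovay-Kitaev algorithm. arXiv:2112.02040.
\bibitem{} Corwin, L. and Greenleaf, F. P. (1990). {\em Representations of Nilpotent Lie Groups and their Applications, Part I.} Cambridge University Press.
\bibitem{} Dedecker, J., Dehling, H. and Taqqu, M. S. (2015). Weak convergence of the empirical process of intermittent maps in ${\mathbb L}^2$ under long-range dependence. {\em Stoch. Dyn.} 15. arXiv:1311.5873.
\bibitem{} Dolgopyat, D. (2000). On dynamics of mostly contracting diffeomorphisms. {\em Comm. Math. Phys.} 213.
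\bibitem{} Durand, B., Romashchenko, A. and Shen, A. (2012). Fixed-point tile sets and their applications. {\em J. Comput. System Sci.} 78.
\bibitem{} G\'acs, P. (1986). Reliable computation with cellular automata. {\em J. Comput. System Sci.} 32.
\bibitem{} Gou\"ezel, S. (2004). Central limit theorem and stable laws for intermittent maps. {\em Probab. Theory Related Fields} 128.
\bibitem{} Gou\"ezel, S. (2006). Decay of correlations for nonuniformly expanding systems. {\em Bull. Soc. Math. France} 134.
\bibitem{} Guivarc'h, Y. (1973). Croissance polynomiale et p\'eriodes des fonctions harmoniques. {\em Bull. Soc. Math. France} 101.
\bibitem{} Hahn, E. L. (1950). Spin echoes. {\em Phys. Rev.} 80.
\bibitem{} Kalle, C. and Zeegers, B. (2022). Decay of correlations for critically intermittent systems. arXiv:2206.07601.
\bibitem{} Korepanov, A., Kosloff, Z. and Melbourne, I. (2016). Explicit coupling argument for nonuniformly hyperbolic transformations. arXiv:1602.03795.
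\bibitem{} Liverani, C., Saussol, B. and Vaienti, S. (1999). A probabilistic approach to intermittency. {\em Ergodic Theory Dynam. Systems} 19.
\bibitem{} Moore, C. (1990). Unpredictability and undecidability in dynamical systems. {\em Phys. Rev. Lett.} 64.
\bibitem{} Pesin, Y., Senti, S. and Shahidi, F. (2020). Area preserving surface diffeomorphisms with polynomial decay of correlations are ubiquitous. arXiv:2003.08503.
\bibitem{} Pomeau, Y. and Manneville, P. (1980). Intermittent transition to turbulence in dissipative dynamical systems. {\em Comm. Math. Phys.} 74.
\bibitem{} Sardharwalla, I. S. B., Cubitt, T. S., Harrow, A. W. and Linden, N. (2016). Universal refocusing of systematic quantum noise. arXiv:1602.07963.
\bibitem{} Sarig, O. (2002). Subexponential decay of correlations. {\em Invent. Math.} 150.
\bibitem{} Young, L.-S. (1998). Statistical properties of dynamical systems with some hyperbolicity. {\em Ann. of Math.} 147.
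\bibitem{} Young, L.-S. (1999). Recurrence times and rates of mixing. {\em Israel J. Math.} 110.
\end{thebibliography}

\end{document}
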